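\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Fit}{\operatorname{Fit}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pp}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}

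\begin{document}

\title{Large finite groups acting on rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite group acting faithfully on an $n$-dimensional rationally connected variety has a normal nilpotent subgroup of index at most $n^{(1+o(1))n}$. The exponent is optimal, already for the Cremona group of rank $n$.

We also determine where a large index comes from. Up to a factor $n^{o(n)}$, it is the product of the orders of the large alternating composition factors, and the degrees of these factors add up to at most $(1+o(1))n$. Solvable groups and groups of Lie type contribute only to the error term. The same statements hold for klt singularities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the size of finite groups acting on Fano varieties and, more generally, on rationally connected varieties. By Jordan's theorem, a finite subgroup of $\GL_n(\C)$ has a normal abelian subgroup whose index is bounded in terms of $n$. Weisfeiler \cite{Wei84} and Collins \cite{Col07} showed that symmetric groups are the worst case: the optimal bound is $(n+1)!$ for $n\geq 71$.

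Prokhorov and Shramov \cite{PS16}, together with Birkar's boundedness theorem \cite{Bir21}, extended Jordan's theorem to birational automorphisms of rationally connected varieties. Their argument gives no rate of growth for the bound. Explicit estimates in every dimension are available for $p$-groups \cite{Xu20,KZ24,Hau26}. For a symmetric group $S_k$ acting in dimension $n$, Esser, Ji, and Moraga \cite{EJM23} proved a quadratic bound on $k$, which Koll\'ar and Zhuang \cite{KZ24} improved to $k\leq 4n+1$. The examples in \cite{EJM23} have $k=n+\sqrt{2n}+O(1)$, and they suggest that nonlinear actions are asymptotically no larger than linear ones.

We prove this for all finite groups, modulo a normal nilpotent subgroup. Recall that the \emph{Fitting subgroup} $\Fit(G)$ is the largest such subgroup of $G$.

\begin{introthm}\label{thm:A}
Let $J(n)$ be the supremum of $|G:\Fit(G)|$ over all finite groups $G\leqslant \Bir(X)$, where $X$ is a rationally connected variety of dimension $n$. Then
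\[
\lim_{n\to\infty}\frac{\log J(n)}{n\log n}=1.
\]
The same limit holds if one only allows $X=\pp^n$.
\end{introthm}

For instance, the largest finite semisimple group acting on an $n$-dimensional Fano variety has order $(n!)^{1+o(1)}$.

The group $\Fit(G)$ is abelian if $G$ has trivial Frattini subgroup, and its Sylow $p$-subgroups are always abelian for $p>n+1$ \cite{Xu20}. We do not prove that ``nilpotent'' can be replaced by ``abelian'' in general; see Question~\ref{q:abelian}.

\subsection{The structure of large groups}
Theorem~\ref{thm:A} follows from a description of the index for each individual group.

\begin{introthm}\label{thm:B}
Let $0<\epsilon<1$ and let $n$ be sufficiently large in terms of $\epsilon$. Let $X$ be a rationally connected variety of dimension at most $n$, and let $G\leqslant\Bir(X)$ be finite. List, with multiplicity, the composition factors $A_{k_1},\dots,A_{k_s}$ of $G$ that are alternating of degree at least $n^\epsilon$. Then
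\[
k_1+\dots+k_s\leq(1+\epsilon)n
\qquad\text{and}\qquad
|G:\Fit(G)|\leq n^{25\epsilon n}\,k_1!\cdots k_s!.
\]
\end{introthm}

The index is trivially at least $\prod_i|A_{k_i}|$. So an index of size $n^{cn}$, with $c>0$ fixed, can only be caused by large alternating groups. There is also a local version.

\begin{introthm}\label{thm:C}
The conclusions of Theorem~\ref{thm:B} hold for every finite group acting faithfully on a klt singularity $(X;x)$ of dimension at most $n$.
\end{introthm}

The case of one symmetric group gives the asymptotics expected in \cite{EJM23}.

\begin{introcor}\label{cor:D}
The largest $k$ such that $S_k$ acts faithfully on an $n$-dimensional Fano variety is $(1+o(1))n$. The same is true for $n$-dimensional klt singularities.
\end{introcor}

\subsection{Fibrations and Hilbert functions}
The geometric input is Theorem~\ref{thm:balanced}. It produces an equivariant fibration such that the anticanonical ring, restricted to a $d$-dimensional fiber, has Hilbert function close to $m^d$ for \emph{every} $m\geq1$. We then show that a group which is too large forces this ring to grow faster.

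The construction builds on several earlier ideas. The passage from log canonical centers through general points to fibrations goes back to McKernan \cite{McK02}. The functional that we minimize is a finite-level form of the one used for K\"ahler--Ricci soliton degenerations \cite{HL24,BLXZ23}. Lemma~\ref{lem:sum} is a form of an inequality of Xu and Zhuang \cite{XZ21}, and the use of a smallest minimizing center follows Zhuang \cite{Zhu21}. Lemma~\ref{lem:frob} is an estimate for the Frobenius--Seshadri constants of Musta\c{t}\u{a} and Schwede \cite{MS14}. The related problem of producing adjoint sections at a prescribed point is treated in recent work on Fujita's conjecture \cite{Han26,OAI26}, which we do not use.

The main theorems depend on the classification of finite simple groups. Sections~\ref{sec:fib} and~\ref{sec:alt} and Proposition~\ref{prop:solv} do not.

\subsection{Outline}
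Section~\ref{sec:prelim} collects facts about groups and singularities. The fibrations are constructed in Section~\ref{sec:fib}. Section~\ref{sec:alt} treats products of alternating groups, and Section~\ref{sec:other} treats groups of Lie type and solvable groups. The main theorems are assembled in Section~\ref{sec:proofs}. Section~\ref{sec:ex} contains examples and questions.

\subsection*{Notation}
Varieties are complex, and Fano varieties are klt. The letter $C$ denotes an absolute constant, which may change from line to line. The log discrepancy of a valuation $v$ is $A(v)$. Characters of abelian groups are written additively.

\section{Preliminaries}\label{sec:prelim}

In this section, we recall what we need about finite groups, representations of symmetric groups, and log canonical centers.

\subsection{Finite groups}

\begin{lemma}\label{lem:groups}
The following statements hold.
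\begin{enumerate}
\item An abelian $p$-group acting faithfully on a rationally connected variety of dimension at most $n$ has rank at most $2n$ \cite[Section 3]{KZ24}.
\item If $G$ is solvable with Frattini subgroup $\Phi$, then $\Fit(G/\Phi)=\Fit(G)/\Phi$. This group is a faithful, completely reducible $G/\Fit(G)$-module, possibly of mixed characteristic \textup{(Gasch\"utz)}.
\item Suppose that a solvable group acts faithfully on a sum of irreducible modules over prime fields, whose dimensions add up to $D$. Then it has a normal abelian subgroup of index at most $9^D$.
\item Let $k\geq4$. A subgroup of $S_r$ with no alternating composition factor of degree greater than $k$ has order at most $k^r$ \cite[Corollary 1.5]{Mar02}.
\end{enumerate}
\end{lemma}

For (3), the Fong--Swan theorem embeds the group in $\GL_D(\C)$, where the bound is due to Dornhoff \cite{Dor70}.

\begin{lemma}\label{lem:lie}
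Let $T$ be a sufficiently large finite simple group of Lie type. There are $a\geq1$, a prime power $q$, and a subgroup $V\leqslant T$ isomorphic to the additive group of $a\times a$ matrices over $\mathbb F_q$, with the following properties. We identify characters of $V$ with matrices by the trace pairing, and take conjugates under $N_T(V)$.
\begin{enumerate}
\item We have $|T|\leq|V|^C$, and $T$ contains $(\mathbb Z/2)^a$.
\item There are at most $q^{2ar}$ characters of rank $r$.
\item A character of rank $a$ has at least $|V|^{1/2}/4$ conjugates.
\item Two characters of ranks $r$ and $r'$ have conjugates whose sum has rank $\min(a,r+r')$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the Lie rank is bounded, take $a=1$. Let $V$ be a root group in a subgroup $\SL_2(q)$ or $\operatorname{PSL}_2(q)$, or the center of a Sylow $2$-subgroup if $T$ is a Suzuki group. Each nonzero character has at least $(q-1)/2\geq2$ conjugates, and the claims follow.

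Otherwise $T$ is classical. A Levi subgroup contains a central quotient of $\SL_{2a}(q)$, where $a\geq2$ is comparable to the Lie rank. Let $V$ be the upper right $a\times a$ block. The required $2$-group lies in $V$ if $q$ is even, and consists of diagonal matrices if $q$ is odd. The group $\SL_a(q)\times\SL_a(q)$ acts on characters by left and right multiplication, with orbits determined by rank and determinant. This gives (1)--(3).

For (4), suppose $r'<a$ and put $t=\min(r',a-r)$. Use $\operatorname{diag}(P,0)$ and $\operatorname{diag}(P',I_t,0)$, where $P$ is invertible and diagonal of size $r$, and $P'$ is strictly upper triangular of rank $r'-t$. The case $r<a$ is symmetric. If $r=r'=a$, use a companion matrix with the prescribed determinant and without the eigenvalue $-1$.
\end{proof}

\begin{lemma}\label{lem:mult}
Let a finite group $H$ act on a $\C$-algebra $R$ that is a domain. Let $U,W\subset R$ be submodules. If $H$ acts on $U$ by a character and $W$ is multiplicity free, then $\dim UW=\dim U\cdot\dim W$.
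\end{lemma}

\begin{proof}
The kernel of $U\otimes W\to R$ is a sum of subspaces $U_i\otimes W_i$, where the $W_i$ are the irreducible summands of $W$. It contains no nonzero pure tensor, so it vanishes.
\end{proof}

\subsection{Representations of symmetric groups}
Let $V_\lambda$ be the irreducible representation of $S_b$ with Young diagram $\lambda$. The row lengths are $\lambda_j$ and the column lengths are $\lambda'_j$. A vector is \emph{symmetric} or \emph{antisymmetric} in a block of letters if the symmetric group of the block acts on it trivially or by the sign. Let $\tau_s(\lambda)$ be the number of boxes lying neither in the first $s$ rows nor in the first $s$ columns. Let $\square$ be the $s\times s$ diagram.

\begin{lemma}\label{lem:Sb}
The following statements hold.
\begin{enumerate}
\item $V_\lambda$ has a nonzero vector that is antisymmetric in at most $j$ disjoint blocks covering $x$ letters if and only if the first $j$ columns contain at least $x$ boxes. The same holds for symmetric vectors and rows.
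\item $V_\lambda$ is spanned by vectors for which all but $\tau_s(\lambda)$ letters are divided into at most $s$ symmetric blocks and at most $s$ antisymmetric blocks.
\item The restriction of $V_\lambda$ to $(S_{s^2})^q$ contains $V_\square^{\boxtimes q}$ for some $q\geq\tau_s(\lambda)/s^2$.
\item If $\lambda$ contains a diagram with $x$ boxes and hook lengths at most $y$, then $\dim V_\lambda\geq(x/ey)^x$. In particular, $\dim V_\square\geq(s/6)^{s^2}$.
\item The trace of a transposition on $V_\lambda$, divided by $\dim V_\lambda$, is $\bigl(\sum_j\lambda_j^2-\sum_j\lambda_j'^2\bigr)/\bigl(b(b-1)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Pieri's rule. For (2), restrict to the subdiagram formed by the first $s$ rows and columns, and split off its first $s$ rows.

For (3), tile the quadrant by $s\times s$ cells. If a cell contains a box counted by $\tau_s$, then its upper left diagonal neighbor lies in $\lambda$. The cells that lie in $\lambda$ form a subdiagram, from which they can be removed one at a time.

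Part (4) follows from the hook length formula, and (5) is Frobenius' formula.
\end{proof}

\subsection{Log canonical centers}
When we call $F$ an \emph{lc center} of $(Z,D)$, we include the condition that the pair is lc at the generic point of $F$. We regard $Z$ as an lc center of $(Z,0)$. For a smooth point $x\in Z$, let $\mathcal V_x$ be the set of quasi-monomial valuations whose center contains $x$, including the trivial valuation.

\begin{lemma}\label{lem:sum}
Let $v,w\in\mathcal V_x$, and let $g_1,\dots,g_r\in\cO_{Z,x}$ be nonzero. There is $u\in\mathcal V_x$ with $A(u)\leq A(v)+A(w)$ and $u(g_i)\geq v(g_i)+w(g_i)$ for all $i$.
\end{lemma}

\begin{proof}
We may assume that $v$ and $w$ are nontrivial and that all $v(g_i)+w(g_i)$ are positive. Put $t=A(v)+A(w)$. Choose positive rationals $y_i\leq v(g_i)+w(g_i)$ and a positive integer $l$ with all $l/y_i$ integral. Let $\mathfrak c=(g_1^{l/y_1},\dots,g_r^{l/y_r})$. The summation formula \cite[Corollary 2]{JM08} gives
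\[
\mathcal J(\mathfrak c^{t/l})=\sum_{t_i\geq0,\ \sum t_i=t}\mathcal J\Bigl(\sum_i\frac{t_i}{y_i}\dv g_i\Bigr).
\]
Each divisor $D$ on the right satisfies $v(D)+w(D)\geq t$, so it is not klt at $x$. Hence some $u\in\mathcal V_x$ has $u(\mathfrak c)=l$ and $A(u)\leq t$.

Retract $u$ to a fixed log resolution of $\dv\prod g_i$. The valuations in $\mathcal V_x$ that are monomial on this resolution and have $A\leq t$ form a compact set. So we can let $y_i$ tend to $v(g_i)+w(g_i)$.
\end{proof}

\begin{lemma}\label{lem:adj}
Let $F$ be an lc center of $(Z,D)$, with $Z$ smooth. There is a dense open set $F^\circ\subset F$ with the following property. Let $D'$ be an effective $\Q$-divisor not containing $F$, and let $y\in F^\circ$. Then $(Z,D+D')$ is lc at $y$ if and only if $(F,D'|_F)$ is. In that case, every lc center of $(F,D'|_F)$ through $y$ is an lc center of $(Z,D+D')$.
\end{lemma}

\begin{proof}
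Assume $F\neq Z$, and take a log resolution of $D$ and of the ideal of $F$. Choose a smooth $F^\circ$ along which $(Z,D)$ is lc and over which every stratum in the preimage of $F$ is smooth.

Suppose $(F,D'|_F)$ is lc at $y$. At a point over $y$, the restriction of $D'$ to the minimal stratum through that point is lc. By inversion of adjunction \cite{Kaw07}, $(Z,D+D')$ is lc at $y$. The other assertions follow by adjunction to a divisor of log discrepancy zero with center $F$, at a general point of its fiber over $y$.
\end{proof}

\begin{lemma}\label{lem:nadel}
Let $Y$ be a Fano variety, let $l\geq0$ be an integer, and let $D\sim_\Q-cK_Y$ be effective with $c<l+1$. Suppose that a smooth point $x$ is an lc center of $(Y,D)$. Let $y_1,\dots,y_r$ be smooth points at which $(Y,D)$ is not lc. Then some section of $-lK_Y$ vanishes at every $y_i$ but not at $x$.
\end{lemma}

\begin{proof}
Add to $D$ a small multiple of a general very ample divisor through $x$, and then decrease the coefficient of $D$ very slightly. This makes $x$ an isolated point of the non-klt locus, while each $y_i$ stays in that locus. Now apply Nadel vanishing to the $\Q$-Cartier Weil divisor $-lK_Y$.
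\end{proof}

\subsection{Generic points}
Fix a countable algebraically closed field $k_0\subset\C$ over which a variety $X$ and the given data on it are defined. A closed point is \emph{generic} if it lies on no proper subvariety defined over $k_0$. The group $\Aut(\C/k_0)$ is transitive on generic points.

A \emph{fibration} is a dominant rational map over $k_0$ with irreducible general fibers. A \emph{generic fiber} $Z$ is the closure of the fiber through a generic point $x$. It is smooth at $x$. It is defined over the algebraic closure $k_Z$ of the field generated over $k_0$ by the image of $x$. A point of $Z$ is generic in $X$ exactly when it is generic in $Z$ over $k_Z$.

\section{Fibrations with controlled Hilbert function}\label{sec:fib}

In this section, we prove the geometric statement on which the rest of the paper rests.

\begin{theorem}\label{thm:balanced}
Let $0<\eta<1$ and let $n$ be sufficiently large in terms of $\eta$. Let $X$ be rationally connected with $1\leq\dim X\leq n$, and let $\Gamma\leqslant\Bir(X)$ be finite. There are an equivariant fibration $X\dashrightarrow B$ of relative dimension $d\geq1$, a real number $1\leq\omega\leq n^{\eta d}$, and a graded domain $R=\bigoplus_{m\geq0}R_m$ with an action of $N=\ker(\Gamma\to\Bir(B))$, such that the following hold.
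\begin{enumerate}
\item $C^{-d}\omega m^d\leq\dim R_m\leq C^d\omega m^d$ for all $m\geq1$.
\item $N$ acts faithfully on $R_{n+2}$. The isomorphism class of each $N$-module $R_m$ is invariant under conjugation by $\Gamma$.
\item For $H\leqslant N$, let $\rho(H)$ be the sum of the dimensions of the distinct irreducible $H$-modules in $R_{n^5}$. If $H$ has exponent at most $n$, then $\rho(H)\geq|H|^{1/2}$.
\item If $2\leq m\leq n$ and $H\leqslant N$ acts by a character on a subspace $U\subset R_m$, then
\[
\dim U\leq C^d\rho(H)^{-\theta}\dim R_m,\qquad\text{where }\theta=\frac{\log m}{6\log n}.
\]
\end{enumerate}
\end{theorem}

The base $B$ is again rationally connected, so the theorem can be iterated. This gives a normal series of $\Gamma$. We call its factors $N$, together with their rings $R$, the \emph{stages} of $\Gamma$. The numbers $d$ of the stages add up to at most $n$.

We first refine a given fibration into lc centers of small volume.

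\begin{proposition}\label{prop:cut}
Let $\Gamma$ act on a projective variety $X$, and let $M$ be an ample $\Q$-divisor with invariant class. Consider an equivariant fibration with generic fiber $Z$ of dimension $z\geq1$, and let $c>0$ be rational. There is an equivariant fibration whose generic fibers $F\subset Z$, of some dimension $f\geq0$, satisfy the following.
\begin{enumerate}
\item Either $F=Z$, or $F$ is an lc center of $(Z,D|_Z)$ for an effective $D\sim_\Q cM$ not containing $Z$.
\item $(cM)^f\cdot F\leq144^zf!$.
\end{enumerate}
\end{proposition}

\begin{proof}
After rescaling, $M$ is very ample. Let $W_m$ be the degree $m$ part of the homogeneous coordinate ring of $Z$, and let $x\in Z$ be generic. For $v\in\mathcal V_x$, put
\[
\mu_m(v)=\sum_\lambda e^{-\lambda}\dim\operatorname{gr}^\lambda_vW_m,
\qquad
\Psi(v)=\frac mcA(v)+\log\mu_m(v).
\]
Here $m$ is large and will be fixed in Step 4. Note that $\mu_m(v)$ is the minimum of $\sum_ie^{-v(s_i)}$ over all bases $(s_i)$ of $W_m$. It is attained by the bases compatible with the filtration of $v$.

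\medskip
\emph{Step 1: The fibration.} For a fixed basis, the function $\frac mcA(v)+\log\sum e^{-v(s_i)}$ attains its minimum on the cone complex of a log resolution of $\sum\dv s_i$. By resolution in families and noetherian induction, only finitely many such functions occur as the basis varies. So $\Psi$ has a minimizer.

Let $v$ and $w$ be minimizers, and choose a basis compatible with both. Apply Lemma~\ref{lem:sum} to $v/2$ and $w/2$, using this basis and generators of the ideals of the two centers. The function $(y_i)\mapsto\log\sum e^{-y_i}$ is convex and decreasing, so the resulting $u$ is a minimizer. Its center lies in both centers. Hence there is a smallest center $F_x$ of a minimizer.

The assignment $x\mapsto F_x$ commutes with $\Gamma$ and with $\Aut(\C/k_0)$. So it defines an equivariant rational map to a Chow variety. Also, $\min\Psi$ and $\dim F_x$ do not depend on the generic point $x$. If $y\in F_x$ is generic, then a minimizer with center $F_x$ is also a minimizer at $y$. Thus $F_y\subset F_x$, and so $F_y=F_x$. This shows that the $F_x$ are the generic fibers of a fibration. Fix $F=F_x$ and a minimizer $v$ with center $F$.

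\medskip
\emph{Step 2: The divisor.} For any basis compatible with $v$, put
\[
p_i=\frac{e^{-v(s_i)}}{\mu_m(v)},\qquad D=\frac cm\sum_ip_i\dv s_i.
\]
Let $y\in F$ be generic and let $w\in\mathcal V_y$. Lemma~\ref{lem:sum}, applied to $v$ and $tw$, gives $u$ with
\[
0\leq\Psi(u)-\Psi(v)\leq\frac{tm}c\bigl(A(w)-w(D)\bigr)+O(t^2).
\]
So $(Z,D)$ is lc at $y$. Differentiating $\Psi(tv)$ at $t=1$ gives $A(v)=v(D)$. If $F\neq Z$, then $F$ is therefore an lc center. The conditions that the pair be lc at $y$ with a given divisorial lc place define a rational polytope of weights $(p_i)$. So we can also achieve them with rational weights. This proves (1).

\medskip
\emph{Step 3: We have $\mu_{2m}(v)\leq2^{z+1}\mu_m(v)$ for large $m$.} Implied constants in this step do not depend on $m$ or $v$.

Let $\Sigma_m\subset\mathbb Z^z$ be the set of initial exponents of elements of $W_m$ at $x$, in fixed local coordinates. These form a semigroup, which contains all lattice points of large degree in any closed subcone interior to its cone \cite[Theorem 1.6]{KK12}. So all but $o(m^z)$ points $\alpha\in\Sigma_{2m}$ have both $\lfloor\alpha/2\rfloor$ and $\lceil\alpha/2\rceil$ in $\Sigma_m$. For these, if $\lfloor\alpha/2\rfloor$ is the exponent of a section with $v>\lambda$, then so is $\alpha$. Hence
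\[
\dim W_{2m}/\{v>\lambda\}\leq2^z\dim W_m/\{v>\lambda\}+o(m^z).
\]
Integrating against $e^{-\lambda}d\lambda$ gives $\mu_{2m}(v)\leq2^z\mu_m(v)+o(m^z)$.

It remains to bound $\mu_m(v)/m^z$ from below. Put $t=1+mA(v)\deg Z$. Since $v(s)\leq A(v)\operatorname{mult}_xs$, all nonzero elements of $W_{\lfloor m/t\rfloor}$ have $v\leq1$. Multiplying them by a form that does not vanish at $x$, we get $\mu_m(v)\geq(m/t)^z/(e\,z!)$. Comparing $\Psi(v)$ with the value at the trivial valuation now gives $(t-1)/(c\deg Z)\leq z\log t+O(1)$. So $t$ is bounded, as required.

\medskip
\emph{Step 4: The volume.} Assume $f\geq1$, and trivialize $M$ near the generic point of $F$. Each $\operatorname{gr}_v^\lambda\cO_{Z,F}$ is a vector space over $\C(F)$. Let $r_\lambda$ be the dimension of the $\C(F)$-span of $\operatorname{gr}^\lambda_vW_m$. Put $r=\sum e^{-\lambda}r_\lambda$ and $h=\dim W_m|_F$. Multiplying $r_\lambda$ independent elements by lifts of a basis of $W_m|_F$ shows that
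\begin{equation}\label{eq:hr}
hr\leq\mu_{2m}(v).
\end{equation}

Write the elements of $\operatorname{gr}^\lambda_vW_m$ in terms of those $r_\lambda$ elements, with coefficients in $\C(F)$. Take a generic $y\in F$ that is general for all choices made so far. Put $l=\lfloor2fm/c\rfloor$ and $P=\binom{l+f}f$. On a subspace of $\operatorname{gr}^\lambda_vW_m$ of codimension at most $r_\lambda P$, all coefficients vanish to order at least $l+1$ at $y$. Choose a basis compatible with $v$ and with these subspaces, and form $D$ as in Step 2.

The valuation $v$ is monomial along a stratum that is smooth over $F$ at some point above $y$. Define $w\in\mathcal V_y$ by keeping the weights of $v$ and giving a small weight $t>0$ to lifts of $f$ local coordinates of $F$ at $y$. Then $A(w)=A(v)+ft$, and $w\geq v$ on $\cO_{Z,y}$. The basis elements in the chosen subspaces satisfy $w\geq v+t(l+1)$. Since $(Z,D)$ is lc at $y$ and $v(D)=A(v)$, we obtain
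\[
f\geq\frac cm(l+1)\Bigl(1-\frac{Pr}{\mu_m(v)}\Bigr).
\]
Therefore $\mu_m(v)\leq2Pr$. With \eqref{eq:hr} and Step 3, this gives $h\leq2^{z+2}P\leq2^{z+2}(9m/c)^f$.

On the other hand, projecting $F$ birationally onto a hypersurface shows that
\[
h\geq\min(\deg F,m/2)\,(m/2)^f/f!.
\]
So $\min(\deg F,m/2)\leq2^{z+2}(18/c)^ff!$. If $m/2$ exceeds the right side for all $f\leq z$, then (2) follows.
\end{proof}

Next, we show that an isolated lc center at a generic point forces the volume to be large.

\begin{lemma}\label{lem:frob}
Let $M$ be an ample $\Q$-divisor on a projective variety $Z$ of dimension $d\geq1$. Let $x$ be generic over a field of definition of $(Z,M)$. Suppose that $x$ is an lc center of an effective divisor $D\sim_\Q cM$ with $c\leq\sigma$. Then for arbitrarily large $q$ there is $m\leq2\sigma q$, with $mM$ Cartier, such that $H^0(Z,mM)$ surjects onto $\cO_x/\fm_x^q$ and has image of dimension at least $q^d$ in $\cO_x/\fm_x^{dq}$. In particular, the Seshadri constant of $2\sigma M$ at $x$ is at least $1$.
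\end{lemma}

\begin{proof}
Assume that $M$ is very ample, and write $D=a\dv s$ for a form $s$ of degree $m_0$. Let $E$ be an lc place centered at $x$. Choose $0<a'<a$ with
\[
a'\ord_Es+\tfrac\sigma2\ord_E\fm_x>A(E).
\]
Let $z_1,\dots,z_d$ be ratios of linear forms with a common denominator that are \'etale coordinates at $x$.

Spread $Z$ and the $z_i$ out over a finitely generated ring $\Lambda_0$, and $x,s,E$ over a finitely generated ring $\Lambda\supset\Lambda_0$. Since $x$ is generic, $\operatorname{Spec}\Lambda$ dominates the model of $Z$. We may assume that this map is flat. Now pass to a geometric generic point $\operatorname{Spec}\Omega$ of $\operatorname{Spec}\Lambda/p$, for a large prime $p$. There, $Z$ is defined over an algebraically closed field $\kappa\subset\Omega$, and $x$ is still generic over $\kappa$. So $x$ embeds $K=\kappa(Z)$ in $\Omega$.

The $F$-pure threshold is at most the lc threshold, and converges to it as $p\to\infty$ \cite{HY03,MTW05}. Hence, for large powers $q$ of $p$,
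\[
s^{\lceil a'q\rceil}\notin\fm_x^{[q]}
\qquad\text{and}\qquad
s^{\lceil a'q\rceil}\fm_x^{\lceil\sigma q/2\rceil}\subset\fm_x^{[q]}.
\]
The first statement holds at general closed points of $\operatorname{Spec}\Lambda$. It passes to $\Omega$ because it asserts that a Taylor coefficient is nonzero. The second holds because $g\notin\fm_x^{[q]}$ implies $\ord_Eg\leq qA(E)$. Multiplying $s^{\lceil a'q\rceil}$ by a suitable monomial in the $z_i-z_i(x)$, we get a form of degree $m\leq2\sigma q$ that spans the socle of $\cO_x/\fm_x^{[q]}$.

We have $\cO_x/\fm_x^{[q]}=K\otimes_{K^q}\Omega$, and its socle is spanned by
\[
\prod_i(z_i\otimes1-1\otimes z_i)^{q-1}=\sum_{0\leq\alpha_i<q}z^\alpha\otimes z^{(q-1,\dots,q-1)-\alpha}.
\]
The image of the forms of degree $m$ is $U\otimes_{K^q}\Omega$ for a $K^q$-subspace $U\subset K$. The monomials $z^\alpha$ above are a basis of $K$ over $K^q$. So $U\otimes\Omega$ contains the socle only if $U=K$. Thus the forms of degree $m$ surject onto $\cO_x/\fm_x^{[q]}$.

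Finally, $\fm_x^{dq}\subset\fm_x^{[q]}\subset\fm_x^q$, and the rank of a jet matrix in characteristic zero is at least its rank over $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
\emph{Step 1: The choice of the fiber.} By the equivariant minimal model program \cite{BCHM10,PS16}, we may assume that $X$ is a $\Gamma$-Mori fiber space. Its generic fiber $Y$ is a Fano variety. Choose an ample $M$ with invariant class and $M|_Y=-K_Y$. We say that an effective divisor $D\sim_\Q-cK_Y$ has \emph{cost} $c$.

Put $F_{-n}=Y$. For $j\geq-n$, obtain $F_{j+1}\subset F_j$ from Proposition~\ref{prop:cut} with $c=2^j$, taking all fibers through one generic point $x$. By the volume bound, $F_j=\{x\}$ for large $j$. Let $j_1$ be the last index with $\dim F_{j_1}>0$, and put $\sigma=2^{j_1+1}$.

Let $D_j$ be the divisor of cost $2^j$ that cuts $F_j$ down to $F_{j+1}$, or zero if these are equal. Its existence is a constructible condition, so we may take it to be defined over $k_{F_{j+1}}$. Then $x$ lies in the open set of Lemma~\ref{lem:adj} at every step. Hence
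\begin{equation}\label{eq:centers}
F_j\text{ is an lc center of }\bigl(F_i,(D_i+\dots+D_{j-1})|_{F_i}\bigr)\quad\text{for }i\leq j.
\end{equation}

In particular, every generic point of $Y$ is an lc center of a divisor of cost less than $\sigma$. If $\sigma<1/2$, add two such divisors for two general points and increase one of them slightly. Lemma~\ref{lem:nadel} with $l=0$ then gives a nonconstant regular function on $Y$, which is absurd. So $j_1\geq-2$, and $\ell=2\sigma$ is a positive integer.

Put $w=\lceil\frac\eta2\log_2n\rceil$. Since $\dim F_{j_1-w}\leq n$, there is an index $j_1-w<i\leq j_1$ with $\dim F_{i-1}\leq2^{2/\eta}\dim F_i$. We take the fibration with fiber $F=F_i$, and set
\[
d=\dim F,\qquad L=-\ell K_Y,\qquad\omega=\frac{L^d\cdot F}{d!},\qquad D_F=\sum_{j<i}D_j.
\]
Let $R_m$ be the space of restrictions of sections of $mL$ from $Y$ to $F\cap Y_{\rm sm}$. The group $N$ preserves $Y$ and $F$, so it acts on $R$. Since $\ell/2^{i-1}\leq8n^{\eta/2}$, Proposition~\ref{prop:cut} gives
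\[
\omega\leq(8n^{\eta/2})^d\,144^{2^{2/\eta}d}\leq n^{\eta d}.
\]

\medskip
\emph{Step 2: Existence of sections.} By \eqref{eq:centers} and Lemma~\ref{lem:nadel}, the following holds for every generic $x\in F$.
\begin{quote}
$(*)$ Let $D'$ have cost at most $(m-\frac12)\ell$ and miss $x$. Given finitely many smooth points where $(Y,D_F+D')$ is not lc, some section of $mL$ vanishes at these points but not at $x$.
\end{quote}

Suppose that $r=\dim R_m<(m/2e)^d\omega$. Choose $r$ general points of $F$ such that no nonzero element of $R_m$ vanishes at all of them. We have $rd^d<(mL/2)^d\cdot F$. So some $D'$ of cost $m\ell/2$, not containing $F$, has multiplicity greater than $d$ on $F$ at each of these points. Choosing $x$ outside $D'$, we contradict $(*)$ and Lemma~\ref{lem:adj}. This proves the lower bound in (1).

By Lemma~\ref{lem:frob} for $Y$, the Seshadri constant of $L$ at generic points is at least $1$. So for generic points $x\neq y$ there is a divisor of cost $(n+1)\ell$ that misses $x$ and has multiplicity greater than $n$ at $y$. By $(*)$, the system $|(n+2)L|$ separates generic points. Thus it maps $Y$ birationally onto its image $Y'$, and $N$ acts faithfully on $R_{n+2}$. For $g\in\Gamma$, the fibers $F$ and $gF$ are conjugate under $\Aut(\C/k_0)$, which fixes character values. This proves (2).

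Let $H\leqslant N$ have exponent $t\leq n$. Then $\cO_{Y'}(t)$ descends to an ample line bundle on $Y'/H$. By \cite{EKL95}, its Seshadri constant at a very general point is at least $1/n$. Pulling back, we find a divisor of cost $(n^3+1)(n+2)\ell$ that misses $x$ and has multiplicity greater than $n$ at the other points of $Hx$. By $(*)$, the space $R_{n^5}$ contains the regular representation of $H$. This proves (3).

\medskip
\emph{Step 3: The Okounkov body.} Fix \'etale coordinates on $F$. Let $\nu(s)$ be the smallest exponent of $s$ at $x$ in the graded lexicographic order. For a subspace $U\subset R_m$, we have $|\nu(U)|=\dim U$.

If $x$ is generic over a field of definition of $U$, then $\nu(U)$ is closed under decreasing coordinates. Indeed, $\alpha\notin\nu(U)$ means that, on $U$, the operator $\partial^\alpha$ is a $\C(F)$-linear combination of smaller ones. Such a relation can be differentiated.

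So the Okounkov body $\Delta\subset\mathbb R^d_{\geq0}$ of $R$ is also closed under decreasing coordinates. It is convex and has volume $\omega$ \cite{KK12,LM09}. By \eqref{eq:centers} and Lemma~\ref{lem:frob} for $F$, the body $\Delta'=\Delta\cap\{\sum y_j\leq d\}$ has volume at least $1$. In particular, $\omega\geq1$.

Let $u\in\Delta$ and $I\subset\{1,\dots,d\}$. The fibers of $\Delta'$ in the directions $I$ have volume at most $d^{|I|}/|I|!\leq e^d$. Hence
\[
2^d\omega=\vol(2\Delta)\geq\vol\Bigl(\Delta'+\prod_{j\in I}[0,u_j]\Bigr)\geq e^{-d}\prod_{j\in I}u_j.
\]
Put $Q_u(t)=\prod_j(1+tu_j)$. Summing over $I$, we obtain
\begin{equation}\label{eq:Q1}
Q_u(1)\leq(4e)^d\omega.
\end{equation}

Now let $0\neq U\subset R_m$, and let $mu$ be the mean of $\nu(U)$. A random nonnegative integer with mean $y$ has entropy at most $\log(e(1+y))$. Therefore
\begin{equation}\label{eq:Qm}
\dim U\leq e^dQ_u(m).
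\end{equation}
Since $Q_u(m)\leq m^dQ_u(1)$, this proves the upper bound in (1).

\medskip
\emph{Step 4: Proof of \textup{(4)}.} Choose $x$ generic for $U$, and put $j=\lceil n^5/m\rceil$. Write $mu$ as a convex combination of $d+1$ points of $\nu(U)$. Multiply the coefficients by $j$ and round up. This shows that $\nu(U^{j+d+1})$ has a point that is coordinatewise at least $jmu$. So $\dim U^{j+d+1}\geq2^{-d}Q_u(jm)$. By Lemma~\ref{lem:mult} and (1),
\[
2^{-d}Q_u(jm)\rho(H)\leq\dim R_{(j+d+1)m+n^5}\leq C^d\omega(jm)^d.
\]
The function $\log Q_u(t)$ is convex in $\log t$, and $\log m/\log(jm)\geq\theta$. Interpolating between this inequality and \eqref{eq:Q1} gives $Q_u(m)\leq C^d\omega m^d\rho(H)^{-\theta}$. We conclude by \eqref{eq:Qm} and (1).
\end{proof}

\section{Products of alternating groups}\label{sec:alt}

In this section, we prove that each letter of a large alternating group requires almost one dimension.

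\begin{proposition}\label{prop:alt}
Fix $0<\epsilon<1$ and let $n$ be large. Suppose that $A_{k_1}\times\dots\times A_{k_s}$, with all $k_i\geq n^\epsilon$, acts faithfully on a rationally connected variety of dimension at most $n$. Then $\sum k_i\leq(1+\epsilon/2)n$.
\end{proposition}

The idea is as follows. On a small representation without long columns, a transposition has noticeably more eigenvalues $+1$ than $-1$. Multiplying the largest eigenspace of many commuting transpositions by eigenvectors of all characters then makes the ring grow too quickly. Most of the work goes into excluding long columns.

\begin{lemma}\label{lem:alt}
Fix $0<\beta<1$ and $0<\varepsilon\leq1/100$, and put $\eta=\beta\varepsilon^3/200$. Let $n$ be large and put $b=\lfloor n^\beta\rfloor$. If the group $N$ of Theorem~\ref{thm:balanced} contains $(S_b)^r$, then $rb\leq(1+100\varepsilon)d$.
\end{lemma}

\begin{proof}
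Put $k=rb$, and suppose that $k>(1+100\varepsilon)d$. Set
\[
s=\lfloor b^{1/10}\rfloor,\qquad J=\lfloor b^{\varepsilon^2/100}\rfloor,\qquad m=\lfloor J^\varepsilon\rfloor,\qquad a=\lfloor J^{1-\varepsilon}\rfloor.
\]
By the choice of $\eta$,
\begin{equation}\label{eq:growth}
\dim R_t\leq(J^\varepsilon t)^d\qquad\text{for all }t\geq1.
\end{equation}
An irreducible representation of a product of symmetric groups is given by a tuple $\lambda$ of diagrams. We write $\tau(\lambda)$ for the sum of their numbers $\tau_s$.

\medskip
\emph{Step 1: There is a subgroup $G_1=(S_{b_1})^{r_1}$, with $b_1=\lceil(1-\varepsilon)b\rceil$ and $r_1\geq(1-\varepsilon)r$, such that $\tau(\lambda)\leq k/J^2$ for every constituent $\lambda$ of every $R_t$ with $t\leq J^2$.}

Divide the letters of each factor into intervals of length $s^2$, which we call \emph{chunks}, leaving out fewer than $s^2$ letters. At first all chunks are \emph{active}. Consider the product, over the $r$ factors, of the symmetric groups on the active letters. As long as some $R_t$ with $t\leq J^2$ has a constituent $\lambda$ for this group with $\tau(\lambda)>k/J^2$, we perform the following round.

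In each factor, take the largest $q$ such that the restriction to $(S_{s^2})^q$ contains $V_\square^{\boxtimes q}$, and place these squares on $q$ chunks. The restriction then contains $V_\square^{\boxtimes q}\boxtimes V_\mu$ for some $\mu$ not containing $\square$. By Lemma~\ref{lem:Sb}(2), $V_\mu$ has a vector that is symmetric or antisymmetric in each of at most $2s$ blocks covering its letters. Take these blocks to be intervals. Deactivate the $q$ chunks that carry squares and the at most $2s$ chunks that meet two blocks.

The round produces a subspace $W\subset R_t$ that is a tensor product of copies of $V_\square$. The symmetric group of each chunk that remains active acts on $W$ by a character.

By Lemma~\ref{lem:Sb}(3), each round places more than $k/J^2$ letters in squares. So there are at most $J^2$ rounds. Let $x$ be the total number of letters placed in squares. Applying Lemma~\ref{lem:mult} successively to the subspaces $W$, and then \eqref{eq:growth}, gives
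\[
(s/6)^x\leq J^{(4+\varepsilon)d}.
\]
Thus $x\leq\varepsilon^2k/2$. At most $r(2sJ^2+1)s^2=o(k)$ other letters are inactive. So at most $\varepsilon r$ factors have lost more than $\varepsilon b$ letters. Discard these factors, and keep $b_1$ active letters in each of the others. Restriction does not increase $\tau$, so this proves the claim.

\medskip
\emph{Step 2: A large module of almost symmetric vectors.} By Lemma~\ref{lem:Sb}(2), $R_m$ is spanned by vectors that omit at most $k/J^2$ letters and have at most $s$ symmetric and $s$ antisymmetric blocks in each factor. Sort these vectors by recording whether each letter is symmetric, antisymmetric, or omitted. One class spans a space of dimension at least $3^{-k}\dim R_m$.

Multiply this space by one nonzero vector of the same class, and let $U\subset R_{2m}$ be the $G_1$-module generated by the result. Then $\dim U\geq3^{-k}\dim R_m$. Since the signs cancel, $U$ is spanned by vectors that omit at most $k/J^2$ letters and are symmetric in at most $2s^2$ blocks in each factor.

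\medskip
\emph{Step 3: The module $U$ contains all characters of a large group of transpositions.} Call a diagram of size $b_1$ \emph{thin} if its first row or first column has more than $b_1/2$ boxes. We claim that some constituent of $U$ is thin in at most $\varepsilon r_1$ factors.

Otherwise, $U$ is spanned by vectors that are symmetric or antisymmetric in a block of more than $b_1/2$ letters in each of more than $\varepsilon r_1$ factors. Sorting as before, we find such a system of blocks whose group acts by a character on a subspace of dimension at least
\[
9^{-k}\dim R_m\geq C^{-k}\dim R_{2m}.
\]
For any constant $b'$, this group contains a product $H$ of copies of $S_{b'}$ on at least $\varepsilon k/4$ letters. Parts (3) and (4) of Theorem~\ref{thm:balanced} give $(b'/e)^{\theta\varepsilon k/8}\leq C^k$, where $\theta$ is bounded below in terms of $\beta$ and $\varepsilon$. This fails if $b'$ is large, which proves the claim.

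Fix such a constituent, and let $I$ be its set of non-thin factors. Then $|I|\geq(1-2\varepsilon)r$. Let $E$ be generated by $h=\lfloor\varepsilon b/4\rfloor$ disjoint transpositions in each factor in $I$. A subdiagram of a non-thin diagram with more than $b_1/2$ boxes is neither a row nor a column, so a transposition has both eigenvalues on it. Restricting two letters at a time, we see that $U$ contains every character of $E$.

\medskip
\emph{Step 4: Powers of $U$ have short columns.} Let $c(\lambda)$ be the total number of boxes in the first $s$ columns of the diagrams of $\lambda$. We claim that $c(\lambda)\leq4k/J$ for every constituent $\lambda$ of $U^t\subset R_{2mt}$ with $t\leq J$.

Let $t<J$ and let $\mu$ be a constituent of $U^{t+1}$. It occurs in $V_\lambda\otimes\C[G_1/P]$, where $\lambda$ occurs in $U^t$ and $P$ is the group of a system of blocks from Step 2. The module $V_\mu$ has a vector that is antisymmetric in its first $s$ columns. Intersect these columns with the blocks of a conjugate of $P$. By Mackey's formula and Frobenius reciprocity, $V_\lambda$ has a vector that is antisymmetric in at most $2s^3$ blocks per factor, covering at least $c(\mu)-k/J^2$ letters.

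The first $2s^3$ columns of the diagrams of $\lambda$ contain at most $c(\lambda)+\tau(\lambda)+2s^4r$ boxes. By Lemma~\ref{lem:Sb}(1) and Step 1, we get $c(\mu)\leq c(\lambda)+3k/J^2$. The trivial module has $c\leq rs\leq k/J^2$, so the claim follows.

\medskip
\emph{Step 5: Growth.} Let $\lambda$ be a constituent of $U^t$, with $1\leq t\leq J$. By \eqref{eq:growth}, we have $\dim V_\lambda\leq(2J^{1+2\varepsilon})^d$.

Suppose that a diagram of $\lambda$ has fewer than $\varepsilon b$ boxes in its first $a$ rows, and also in its first $a$ columns. Deleting these rows and columns leaves a diagram with at least $(1-3\varepsilon)b$ boxes and hook lengths at most $2b/a$. By Lemma~\ref{lem:Sb}(4), this factor has dimension at least $(a/6)^{(1-3\varepsilon)b}$. So the number of such factors is at most
\[
(1+7\varepsilon)d/b\leq(1-40\varepsilon)r.
\]
By Step 4, at most $\varepsilon r$ factors have $\varepsilon b$ or more boxes in their first $a$ columns. Hence at least $\varepsilon r$ factors in $I$ have at least $\varepsilon b$ boxes in their first $a$ rows.

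Put $x_i=\varepsilon^2/(4a)$ for these factors, and $x_i=0$ for the other $i\in I$. Let $y_i$ be $2/b$ times the length of the first column of the $i$-th diagram. Then $\sum y_i\leq8r/J$. By Lemma~\ref{lem:Sb}(5) and the Cauchy--Schwarz inequality, a transposition has normalized trace at least $x_i-y_i$ on every subdiagram obtained by removing fewer than $2h$ boxes.

If $y_i\leq1/2$, the invariants of the $h$ transpositions in factor $i$ therefore have relative dimension at least
\[
2^{-h}(1+x_i-y_i)^h\geq2^{-h}\exp\bigl(h(x_i/2-2y_i)\bigr).
\]
If $y_i>1/2$, the right side is at most $2^{-h}$, so some other character or the trivial one has at least this relative dimension. Thus some character of $E$ has multiplicity at least
\[
\frac{\dim V_\lambda}{|E|}\exp\Bigl(hr\Bigl(\frac{\varepsilon^3}{8a}-\frac{16}J\Bigr)\Bigr)
\]
in $V_\lambda$.

The group $G_1$ has at most $\exp(3k/\sqrt b)$ irreducible representations. Apply the last estimate to the largest isotypic component of $U^t$. We find an $E$-eigenspace in $U^t$ of dimension at least $|E|^{-1}e^{\gamma k/a}\dim U^t$, where $\gamma>0$ depends only on $\varepsilon$. By Step 3, multiplication by elements of $U$ embeds this space in every $E$-eigenspace of $U^{t+1}$. Hence
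\[
\dim U^{t+1}\geq e^{\gamma k/a}\dim U^t.
\]
It follows that $\log\dim U^{J+1}\geq\gamma kJ^\varepsilon$. But \eqref{eq:growth} gives $\log\dim U^{J+1}\leq2k\log J$. This is a contradiction for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alt}]
Take $\beta=\epsilon/2$ and $\varepsilon=\epsilon/400$. The stages of $\prod A_{k_i}$ partition its factors. The group $A_k$ contains $S_{k-2}$, and hence $(S_b)^r$ with $rb\geq k-b-2$. This is $(1-o(1))k$ when $k\geq n^\epsilon$. Apply Lemma~\ref{lem:alt} to each stage and add the inequalities.
\end{proof}

\section{Groups of Lie type and solvable groups}\label{sec:other}

In this section, we show that these two classes of groups only contribute $n^{o(n)}$.

We use the following observations about an abelian subgroup $V$ of a stage. If characters $\chi$ and $\chi'$ occur in $R_t$ and $R_{t'}$, then $\chi+\chi'$ occurs in $R_{t+t'}$. Since $R_1\neq0$, the number of characters in $R_t$ is nondecreasing in $t$. For $t\leq n^5$, this number is thus a lower bound for $\rho(V)$.

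\begin{proposition}\label{prop:lie}
Fix $\epsilon>0$ and let $n$ be large. If a product of finite simple groups of Lie type acts faithfully on a rationally connected variety of dimension at most $n$, then its order is at most $n^{\epsilon n}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:groups}(1), there are at most $2n$ factors, so we may discard those of bounded order. For each remaining factor $T_i$, take $V_i$ and $a_i$ from Lemma~\ref{lem:lie}. Then $\sum a_i\leq2n$. For a set $I$ of indices, put $V_I=\prod_{i\in I}V_i$.

Fix a small $\eta>0$, and put $m=\lfloor n^\eta\rfloor$, $\theta_0=\eta/7$, and $\gamma=\theta_0/8$. Consider one stage. Let $\mathcal I$ be its set of factors, and put $\alpha=\sum_{i\in\mathcal I}a_i$.

For each $i\in\mathcal I$, some character of $V_{\mathcal I}$ in $R_{n+2}$ is nonzero on $V_i$. We can conjugate independently in each factor. By Lemma~\ref{lem:lie}(4), a character of full rank in all factors therefore occurs in degree $\alpha(n+2)\leq n^5$. By Lemma~\ref{lem:lie}(3),
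\[
\rho(V_I)\geq4^{-\alpha}|V_I|^{1/2}\qquad\text{for all }I\subset\mathcal I.
\]

There are at most $2^\alpha$ vectors of ranks. Choose one, $(r_i)$, whose eigenspaces have total dimension at least $2^{-\alpha}\dim R_m$. Let $I=\{i:r_i\leq\gamma a_i\}$. By Lemma~\ref{lem:lie}(2), some eigenspace of $V_I$ has dimension at least $2^{-\alpha}|V_I|^{-2\gamma}\dim R_m$. Theorem~\ref{thm:balanced}(4) gives
\[
|V_I|^{\theta_0/4}\leq C^{d+\alpha}.
\]
On the other hand, a sum of $\lceil1/\gamma\rceil$ conjugates of a character with ranks $(r_i)$ has full rank in every factor outside $I$. Hence
\[
4^{-\alpha}|V_{\mathcal I\setminus I}|^{1/2}\leq\dim R_{\lceil1/\gamma\rceil m}\leq(Cn^{2\eta}/\gamma)^d.
\]
Summing over the stages, we obtain $\sum\log|V_i|\leq4\eta n\log n+O_\eta(n)$. Since $|T_i|\leq|V_i|^C$ and $\eta$ is arbitrary, the result follows.
\end{proof}

\begin{proposition}\label{prop:solv}
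Fix $0<\epsilon<1$ and let $n$ be large. If a finite solvable group $G$ acts faithfully on a rationally connected variety of dimension at most $n$, then $|G:\Fit(G)|\leq n^{\epsilon n}$.
\end{proposition}

\begin{proof}
Suppose not. Divide the group and the variety by the Frattini subgroup. By Lemma~\ref{lem:groups}(2), we may then assume that $\Fit(G)$ is a faithful, completely reducible $G/\Fit(G)$-module.

Choose a minimal collection $V_1,\dots,V_u$ of irreducible summands on which $G$ acts through a group $H$ of order greater than $n^{\epsilon n}$. By minimality, $u\leq n\log_2n+1$, and the subgroup $Z_j\trianglelefteq H$ acting trivially on all $V_i$ with $i\neq j$ is nontrivial. In particular, the $V_j$ are pairwise non-isomorphic. So the stages of $G$, taken with $\eta=\epsilon/4$, partition the $V_j$. By Theorem~\ref{thm:balanced}(2), the set of characters in each degree of each stage is $H$-invariant.

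\medskip
\emph{Step 1: The sum $D$ of the dimensions of the $V_j$ over their prime fields is $o(n\log n)$.} Put $K=\lfloor\sqrt{\log n}\rfloor$. By Lemma~\ref{lem:groups}(1), we have $D\leq2nu$, and the characteristics below $K$ contribute at most $2nK$ to $D$.

In one stage, let $V$ be the sum of the $V_j$ of characteristic at least $K$, and let $D'$ be its total dimension. For each such $j$, take a character $\chi$ of $V$ in $R_{n+2}$ that is nonzero on $V_j$. The normal subgroup $Z_j$ fixes no nonzero element of the irreducible dual module $\widehat V_j$. So for some $g\in Z_j$, the difference $g\chi-\chi$ is a nonzero element of $\widehat V_j$. Its conjugates span $\widehat V_j$.

We thus obtain bases of the $\widehat V_j$ consisting of differences $\chi'_\alpha-\chi_\alpha$ of characters in $R_{n+2}$. The $K^{D'}$ characters
\[
\sum_\alpha\bigl(c_\alpha\chi'_\alpha+(K-c_\alpha)\chi_\alpha\bigr),\qquad0\leq c_\alpha<K,
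\]
are distinct, and they occur in degree $KD'(n+2)\leq n^4$. So $D'\log K\leq6d\log n$. Summing over the stages gives $D\leq2nK+6n\log n/\log K$.

\medskip
\emph{Step 2: Reduction to an abelian group.} By Lemma~\ref{lem:groups}(3), $H$ has a normal abelian subgroup $H_0$ of index at most $9^D=n^{o(n)}$. By Clifford's theorem, each $V_j$ is a direct sum of irreducible $H_0$-modules. Let $(W_i)_{i\in\mathcal I}$ be the summands in one stage.

For $I\subset\mathcal I$, let $f(I)$ be the logarithm of the order of the image of $H_0$ in the automorphism group of $W_I=\bigoplus_{i\in I}W_i$. The function $f$ is monotone and submodular. The group $H_0$ acts on each $\widehat W_i$ by scalars of a finite field. So a character with support $I$ has an $H_0$-orbit of size exactly $e^{f(I)}$.

\medskip
\emph{Step 3: The order of $H_0$.} For each $i\in I$, choose a character of $W_I$ in $R_{n+2}$ that is nonzero on $W_i$. The sum of a uniformly random subset of these characters is nonzero on each $W_i$ with probability at least $1/2$. By submodularity, the expected value of $f$ on its support is at least $f(I)/2$. Hence $\rho(W_I)\geq e^{f(I)/2}$.

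Put $m=\lfloor n^\eta\rfloor$. Choose a support $I$ whose eigenspaces have total dimension at least $2^{-|\mathcal I|}\dim R_m$. Then $e^{f(I)}\leq\dim R_m\leq(Cn^{2\eta})^d$. The group $W_{\mathcal I\setminus I}$ acts trivially on these eigenspaces, so Theorem~\ref{thm:balanced}(4) gives $f(\mathcal I\setminus I)=O_\eta(d+|\mathcal I|)$.

Summing over the stages, we get $\log|H_0|\leq2\eta n\log n+O_\eta(n+D)$. By Step 1, this contradicts $|H|>n^{\epsilon n}$.
\end{proof}

\section{Bounds for arbitrary finite groups}\label{sec:proofs}

In this section, we prove the results of the introduction. We use repeatedly that if $N\trianglelefteq G$, then $G/N$ acts faithfully on the rationally connected variety $X/N$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Call $A_k$ \emph{large} if $k\geq n^\epsilon$. Let $\Rad(G)$ be the solvable radical, and let $N$ be the largest normal subgroup of $G$ without large alternating composition factors. We bound the three indices in
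\[
\Fit(G)\leqslant\Rad(G)\leqslant N\leqslant G.
\]
Since $\Fit(G)=\Fit(\Rad(G))$, the first is at most $n^{\epsilon n}$ by Proposition~\ref{prop:solv}.

The group $N/\Rad(G)$ acts faithfully by conjugation on its socle $T_1\times\dots\times T_r$, where the $T_i$ are non-abelian and simple. By Lemma~\ref{lem:groups}(1), $r\leq2n$. As $A_k$ contains an elementary abelian $2$-group of rank at least $k/4$, the degrees of the alternating $T_i$ add up to at most $8n$. These degrees are less than $n^\epsilon$, so these factors have total order at most $n^{8\epsilon n}$. By Proposition~\ref{prop:lie} and the classification, $\prod|T_i|\leq C^nn^{9\epsilon n}$.

By Lemma~\ref{lem:groups}(4), the group induced on the set of factors has order at most $n^{2\epsilon n}$. Each $T_i$ is generated by two elements, so $|\Aut T_i|\leq|T_i|^2$. Therefore $|N:\Rad(G)|\leq n^{21\epsilon n}$.

By maximality of $N$, the socle of $G/N$ is a product $A_{k_1}\times\dots\times A_{k_t}$ of large alternating groups. Its centralizer is trivial. Proposition~\ref{prop:alt} gives $k_1+\dots+k_t\leq(1+\epsilon/2)n$. Hence $t\leq2n^{1-\epsilon}$ and $\log t!=o(n)$. We also have
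\[
|G:N|\leq t!\,k_1!\cdots k_t!,
\]
which proves the bound on the index.

Any other large alternating composition factors of $G$ are composition factors of the image of $G$ in $S_t$. Their degrees add up to at most $\log_2t!=o(n)$. This proves the bound on the degrees.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
In Theorem~\ref{thm:B}, we have $\prod k_i!\leq(2n)^{(1+\epsilon)n}$. Letting $\epsilon$ tend to zero gives the upper bound. For the lower bound, $S_{n+1}$ acts faithfully on $\pp^n$ and has trivial Fitting subgroup for $n\geq4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We follow the reduction in the proof of \cite[Theorem 2]{EJM23}. Pulling back a Koll\'ar component of the quotient pair \cite[Lemma 1]{Xu14} gives a $G$-invariant Koll\'ar component $E$ over $x$. It is of Fano type, and hence rationally connected \cite{Zha06}.

The kernel $Z$ of the action on $E$ acts faithfully, by roots of unity, on the normal line at the generic point of $E$. So $Z$ is central, and $\Fit(G)/Z=\Fit(G/Z)$. Now apply Theorem~\ref{thm:B} to $G/Z$.
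\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Fano varieties are rationally connected \cite{Zha06}, so the upper bounds follow from Theorems~\ref{thm:B} and~\ref{thm:C}. Permutations of coordinates on $\pp^n$ and $\mathbb A^n$ give the lower bounds.
\end{proof}

\section{Examples and questions}\label{sec:ex}

In this section, we discuss how far Theorem~\ref{thm:B} can be improved.

\begin{example}
The group $\prod_iS_{k_i}$ acts faithfully on $\prod_i\pp^{k_i-1}$. So every collection of degrees with $\sum k_i\leq n$ occurs in the Cremona group of rank $n$. The Fano--Fermat varieties of \cite{EJM23} show that $\sum k_i$ can exceed $n+\sqrt{2n}$ on a rationally connected variety, even with a single factor.
\end{example}

\begin{example}\label{ex:wreath}
The group $A_5\wr S_n$ acts faithfully on $(\pp^1)^n$. It has trivial Fitting subgroup and order $60^nn!$. The solvable group $(S_4)^n$ acts on the same variety, and its Fitting subgroup has index $6^n$. So the error factor in Theorem~\ref{thm:B} must be at least exponential in $n$.
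\end{example}

\begin{question}
Is $J(n)=60^nn!$ for large $n$? Does Proposition~\ref{prop:solv} hold with the bound $C^n$?
\end{question}

Our method treats one stage at a time. It does not control a Heisenberg group whose center acts on the fibers of a fibration while its abelian quotient acts on the base. This is why we obtain a nilpotent subgroup rather than an abelian one.

\begin{question}\label{q:abelian}
Does every finite nilpotent group acting faithfully on an $n$-dimensional rationally connected variety have an abelian subgroup of index $n^{o(n)}$?
\end{question}

By the Chermak--Delgado theorem, such a subgroup can be taken to be characteristic at the price of squaring the index. Together with Theorem~\ref{thm:A}, a positive answer would therefore show that the Jordan constant of the Cremona group of rank $n$ is $n^{(1+o(1))n}$.

\end{document}
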